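\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Prym}{\mathrm{Prym}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Primitive Teichm\"uller curves in genus four]
{The infinite families of primitive Teichm\"uller curves in genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

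Let $\Hc(\kappa)$ be the stratum of holomorphic $1$-forms $(X,\omega)$ whose zeros have orders $\kappa$.
The closure $\M$ of a $\GL^+(2,\R)$-orbit in $\Hc(\kappa)$ is an algebraic variety, locally defined by real linear equations in period coordinates \cite{EM,EMM,Fi}.
It is \emph{arithmetic} if these equations can be taken rational.
The tangent space of $\M$ projects onto a symplectic subspace of $H^1(X,\C)$ \cite{AEM}.
Half the dimension of the image is the \emph{rank} of $\M$, and the dimension of the kernel is its \emph{rel}.
A closed orbit projects to a \emph{Teichm\"uller curve} in the moduli space of Riemann surfaces.
This curve is \emph{primitive} if $\omega$ is not pulled back from a surface of lower genus.

Three infinite families of primitive Teichm\"uller curves are known in genus four (see the survey \cite{Mc23}).
Each consists of the primitive curves in an arithmetic orbit closure of rank two and rel zero:
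\begin{itemize}
\item the Weierstrass curves, in the locus $\Prym(6)\subset\Hc(6)$ of forms that are anti-invariant under an involution with two fixed points \cite{Mc06};
\item the gothic curves, in the locus $\Omega G\subset\Hc(2,2,2)$ of \cite{MMW};
\item the arabesque curves, in the locus $\Omega A\subset\Hc(3,3)$ attached in \cite{EMMW} to the quadrilaterals of type $(1,1,2,8)$.
\end{itemize}
Lanneau and Nguyen \cite{LN} classified the curves of the first family, by showing that the discriminant is a complete invariant.
The purpose of this paper is to show that there is no fourth family.

\begin{Theorem}\label{thm:curves}
With finitely many exceptions, every primitive Teichm\"uller curve in genus four is generated by a form in $\Prym(6)$, $\Omega G$ or $\Omega A$.
\end{Theorem}

In particular, eight of the eleven strata of genus four contain only finitely many primitive Teichm\"uller curves.
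By the finiteness theorem of Eskin, Filip and Wright \cite{EFW}, Theorem~\ref{thm:curves} follows from a classification of orbit closures.

\begin{Theorem}\label{thm:loci}
Let $\M$ be an arithmetic orbit closure of rank two and rel zero in any stratum of genus four.
Then either $\M$ consists of branched covers of surfaces in $\Hc(2)$, or $\M$ is one of $\Prym(6)$, $\Omega G$, $\Omega A$.
\end{Theorem}

The nonarithmetic case was settled by Apisa and Aulicino \cite{AA}, so we obtain the full list.

\begin{Corollary}\label{cor:loci}
Apart from loci of covers of surfaces in $\Hc(2)$, there are exactly four orbit closures of rank two and rel zero in genus four: $\Prym(6)$, $\Omega G$, $\Omega A$, and the $(1,1,1,7)$ locus of \cite{EMMW}.
\end{Corollary}

In genus three, the orbit closures of rank two were classified in \cite{NW,ANW,AN16,AN20}, and Apisa gave a short proof in \cite{Ap4}.
In genus four, those of rank at least three are classified in \cite{AW}.
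The closest result to ours is due to Saldin and Yang \cite{SY}, who treated the arithmetic orbit closures of rank two in the single stratum $\Hc(6)$; we do not use their theorem.
Further arithmetic examples have recently appeared in higher genus \cite{Con}.
We do not determine the exceptions in Theorem~\ref{thm:curves}, and we treat neither positive rel nor genus five.

\subsection*{Outline}
As in \cite{AA,SY}, we follow Apisa in degenerating $\M$ to a ``cylinder rigid'' locus of rank one \cite{Ap2,Ap4}.
We also borrow from him the technique of overcollapsing \cite{Ap3} and the idea of a prototype \cite{Ap1}.
What allows us to handle all strata at once is an identity that determines the rel deformation of the boundary.

\begin{enumerate}
\item Collapsing a class of cylinders gives a union of torus covers with marked points, and these points move at rational \emph{speeds}.
Using a residue relation of Benirschke, Dozier and Grushevsky \cite{BDG}, we show that the speed of a point is its residue divided by its cone angle (Lemma~\ref{lm:speeds}).
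This gives a linear relation between speeds and circumferences along every singular leaf (Lemma~\ref{lm:balance}).

\item With this relation we describe all the degenerations in genus four (Proposition~\ref{prop:degen}).
There is one \emph{exceptional} degeneration, with speeds $-2,-1,1,2$.
The cylinder decompositions of the others are of a simple kind, which we call \emph{tame}, except for one pattern in genus three.

\item We show that at most two orbit closures have the exceptional degeneration (Proposition~\ref{prop:exc}).
They will turn out to be $\Omega G$ and $\Omega A$.

\item For every other $\M$ we construct a surface that covers a rectangle with two, three or four handles.
This leads to $\Hc(2)$ or to $\Prym(6)$ (Proposition~\ref{prop:nonexc}).
\end{enumerate}

\section{Cylinder classes and degenerations}\label{sec:degen}

From now on $\M$ is an arithmetic orbit closure of rank two and rel zero. In this section the genus is arbitrary.

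\subsection{Classes of cylinders}
Let $(X,\omega)\in\M$ have zero set $\Sigma$, and let $T\subset H^1(X,\Sigma;\R)$ be the real tangent space of a branch of $\M$.
It is a rational subspace of dimension four on which the intersection form is nondegenerate.
A closed curve $\alpha$ in $X\setminus\Sigma$ has a dual class $\alpha^*\in H^1(X,\Sigma;\R)$.

Two saddle connections or cylinders are \emph{$\M$-parallel} if they define proportional linear forms on $T$.
A \emph{class} is a maximal set $\A$ of $\M$-parallel cylinders.
We write $\ol\A$ for the closure of their union, and we put
$\sigma_\A=\sum_{C\in\A}h_C\,\alpha_C^*$,
where $h_C$ and $\alpha_C$ are the height and the core curve of $C$.
By \cite{Wr15} we have $\sigma_\A\in T$. In other words, shearing or stretching $\A$ keeps the surface in $\M$.
The next lemma is standard.

\begin{Lemma}\label{lm:classes}
\begin{enumerate}
\item A class remains a class on nearby surfaces of $\M$, with the same ratios of heights.
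\item A direction contains at most two classes. If it contains two, $\A$ and $\B$, then $\sigma_\A,\sigma_\B$ span the space of elements of $T$ that vanish on their core curves.
\item All the cylinders of a class transverse to $\A$ have the same proportion of their area in $\ol\A$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If a combination of the $\alpha_C^*$, $C\in\A$, lies in $T$, then its pairing with $T$ is proportional to that of $\sigma_\A$, so it is a multiple of $\sigma_\A$.
Applied to the class containing $\A$ on a nearby surface, this gives (1).
The elements $\sigma_\A$ of the classes in one direction are independent and span an isotropic subspace, which gives (2).
For (3), evaluate $\sigma_\A$ on the core curves.
\end{proof}

A class $\A$ is \emph{generic} if the saddle connections bounding its cylinders are $\M$-parallel to it.
Every class becomes generic after a small perturbation in $\M$.
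A direction transverse to $\A$ is \emph{admissible} if $\ol\A$ contains a saddle connection in this direction.
A \emph{run} of $\A$ is a maximal transverse segment in $\ol\A$ that avoids the singular points. Unless we specify its direction, it is perpendicular to $\A$.

\begin{Lemma}\label{lm:generic}
Let $\A$ be a generic horizontal class for which the vertical direction is admissible.
Then the restriction of $T$ to $\ol\A$ is spanned by $\re\omega$ and $\im\omega$, and every vertical ray in $\ol\A$ hits a zero or leaves $\ol\A$.
\end{Lemma}
\begin{proof}
If $\xi\in T$ vanishes on the core curves of $\A$, it vanishes on their boundary saddle connections.
Its values on cross curves are then the rates of change of the heights along $\omega+it\xi$, so they are proportional to the heights.
This proves the first assertion.
Since $T$ is rational and $\re\omega$ vanishes on a saddle connection of $\ol\A$, the real periods in $\ol\A$ are commensurable.
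An infinite vertical ray in $\ol\A$ would therefore lie in a vertical cylinder.
By Lemma~\ref{lm:classes}(3) the class $\mathcal V$ of this cylinder would be contained in $\ol\A$.
Then $\sigma_{\mathcal V}$ would vanish on the boundary of $\ol\A$, which is nonempty as $\dim T=4$, but not on the core curves of $\A$.
This contradicts genericity.
\end{proof}

\subsection{Degenerations and speeds}
Let $\A$ be as in Lemma~\ref{lm:generic}, and let $G$ be the union of the vertical saddle connections in $\ol\A$.
Letting the heights of $\A$ tend to zero, we get a translation surface $(X',\omega')$, possibly disconnected.
The \emph{faces} of $G$ are the boundary curves of a regular neighborhood of $G$.
The surface $X'$ has a set $P$ of marked points: one for each face of $G$, and one for each zero of $\omega$ outside $G$.
For $p\in P$, let $2\pi e_p$ be the cone angle at $p$, and let $\partial_p$ be a small circle around $p$, viewed as a curve in $X$.
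Let $T_0\subset T$ be the hyperplane of classes that vanish on $G$.
We will use the following results on the boundary of $\M$.

\begin{itemize}
\item[(D1)] The surface $X'$ lies in a connected $\GL^+(2,\R)$-invariant subvariety $\M'$ of a product of strata, with real tangent space $T_0\subset H^1(X',P;\R)$.
The image of $T_0$ in $H^1(X';\R)$ has even dimension \cite{MW,CW,AEM}.

\item[(D2)] Fix $\xi\in T\setminus T_0$.
Every surface $(X',\omega')\in\M'$ can be smoothed to a surface $X(\eps)\in\M$ with periods $\omega'+\eps\xi$, by inserting a small rotated copy of $G$ at its marked points.
Here $\eps$ ranges over the universal cover of a small punctured disc \cite{BCGGM,Be}.

\item[(D3)] Suppose that surfaces of $\M$ converge to a multi-scale differential without horizontal nodes.
Let $\partial_1,\dots,\partial_k$ be the vanishing cycles of the nodes on the top level, and let $e_1,\dots,e_k$ be their numbers of prongs.
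Then
\[
\sum_i \frac{\xi(\partial_i)}{e_i}\,\partial_i^*\in T\qquad\text{for all }\xi\in T .
\]
This is \cite[Theorem 1.2]{BDG}, with the coefficients computed in \cite[\S3]{BDG}.
It says that $T$ is preserved by the logarithm of the monodromy of the first level passage, which is a multitwist with exponents proportional to $1/e_i$.
\end{itemize}

We call every surface in such an $\M'$ a \emph{degeneration} of $\M$.
We fix a rational class $\xi\in T\setminus T_0$ and define the \emph{speed} of $p\in P$ by
\[
s_p=\xi(\partial_p)/e_p\in\Q .
\]
The speeds are well defined up to a common factor.
A zero of $\omega$ outside $G$ has speed $0$, and $\sum e_ps_p=0$ on each component of $X'$.

\begin{Lemma}\label{lm:speeds}
The class $\rho=\sum_p s_p\partial_p^*$ is nonzero, and $T_0$ is spanned by $\re\omega'$, $\im\omega'$ and $\rho$.
The restriction of $\rho$ to $\ol\A$ is a nonzero multiple of $\re\omega$.
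\end{Lemma}
\begin{proof}
Since $\dim T_0=3$, (D1) provides a nonzero element $\sum t_p\partial_p^*$ of $T_0$.
It pairs nontrivially with $T$, so some speed is nonzero.
By (D3) we have $\rho\in T$, and $\rho$ vanishes on $G$.
Its pairing with $\xi$ is $\pm\sum e_ps_p^2\neq0$, and it has no absolute periods on $X'$. This gives the first assertion.
As $\sigma_\A\notin T_0$, the same computation shows that $\rho$ pairs nontrivially with $\sigma_\A$.
The second assertion now follows from Lemma~\ref{lm:generic}.
\end{proof}

Thus $\M'$ is invariant under the \emph{rel deformation}, which moves each $p\in P$ by $s_pu$, for $u\in\C$.
Since $T_0$ is rational, the absolute periods of $\omega'$ lie in a lattice, and every component of $X'$ covers the corresponding torus.
The directions of this lattice are called \emph{rational}. They are the periodic directions of $X'$.
Along the rel deformation, marked points collide only for a discrete set of parameters.

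\subsection{Decompositions}
A \emph{decomposition} of $X'$ is a cylinder decomposition of $(X',P)$ in which every saddle connection joins two points of the same speed.
Every rational direction gives a decomposition after a generic rel deformation. We will usually take it horizontal.
The connected components of the union of its saddle connections are called \emph{spines}, and each spine has a speed.
For a cylinder $C$, let $\delta(C)$ be the speed of its top minus the speed of its bottom.
We say that $C$ is \emph{rising} if $\delta(C)>0$ and \emph{falling} if $\delta(C)<0$.
Changing the sign of $\xi$ exchanges the two notions.

\begin{Lemma}\label{lm:balance}
In a decomposition, every cylinder is rising or falling.
The two kinds form two classes on $X(\eps)$, and in each class the heights are proportional to $|\delta|$.
Moreover, the circumferences are proportional to positive \emph{weights} $w(C)$ such that, for every spine $\Gamma$,
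\begin{equation}\label{eq:balance}
\sum_{p\in\Gamma}e_ps_p
=\sum_{\substack{C\text{ rising}\\ \text{below }\Gamma}}w(C)-\sum_{\substack{C\text{ rising}\\ \text{above }\Gamma}}w(C)
=\sum_{\substack{C\text{ falling}\\ \text{above }\Gamma}}w(C)-\sum_{\substack{C\text{ falling}\\ \text{below }\Gamma}}w(C).
\end{equation}
\end{Lemma}
\begin{proof}
For real $\eps$ the graph $G$ is horizontal, and $X(\eps)$ is filled by the cylinders of $X'$, with the same heights.
We have $\rho=\pm\sum\delta(C)\alpha_C^*$, and $\rho$ is not a multiple of $\im\omega'$.
By Lemma~\ref{lm:classes} and its proof, there are exactly two horizontal classes, and $\delta(C)/h_C$ is constant on each.
The rel deformation preserves the area, so the two constants are nonzero and have opposite signs.

Let $c(C)$ be the circumference of $C$ on $X'$.
Choose $\zeta\in T$ that takes the value $c(C)$ on each rising core curve and vanishes on the falling ones.
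Since $\zeta$ is a multiple of $\xi$ modulo $T_0$, we have $\zeta(\partial_p)=\lambda e_ps_p$ for some constant $\lambda$.
Evaluating $\zeta$ on the boundary of a neighborhood of $\Gamma$ shows that $\lambda\sum_\Gamma e_ps_p$ is the rising circumference below $\Gamma$ minus the rising circumference above $\Gamma$.
Multiply by the speed of $\Gamma$ and sum over all spines. We get $\lambda\sum e_ps_p^2=\sum_{\rm rising}c\,\delta$, so $\lambda>0$, and we put $w=c/\lambda$.
The second equality holds because the total circumferences below and above $\Gamma$ agree.
\end{proof}

The same summation shows that, on each component of $X'$,
\begin{equation}\label{eq:energy}
\sum_{C\text{ rising}}w(C)|\delta(C)|=\sum_{C\text{ falling}}w(C)|\delta(C)|=\sum_p e_ps_p^2 .
\end{equation}
The speeds of the spines met by a run are monotone, so runs have bounded height.

The next lemma is the overcollapsing argument.
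Fix a class $\A$ of a decomposition, and a transverse direction that is not admissible for it.
A point of $P$ \emph{reaches} a boundary component of a cylinder of the other class if it lies on this component, or is joined to it by a segment of $\ol\A$ in the chosen direction.

\begin{Lemma}\label{lm:over}
Let $\A$ be the rising class. For a falling cylinder $C$, let $s^+(C)$ be the greatest speed that reaches its top, and $s^-(C)$ the least speed that reaches its bottom.
Then $(s^+(C)-s^-(C))/|\delta(C)|$ is positive and independent of $C$.
The symmetric statement holds when $\A$ is the falling class.
\end{Lemma}
\begin{proof}
Shear $\A$ so that the chosen direction is vertical, and collapse it. No points collide, so we stay in $\M'$.
Now apply the rel deformation with $u=-i\tau$, where $\tau>0$ is small.
In the new decomposition, $C$ has speed $s^+(C)$ on its top and $s^-(C)$ on its bottom, and its height is $h_C-\tau(s^+(C)-s^-(C))$.
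The remaining cylinders are thin and grow with $\tau$, so they are falling.
By Lemma~\ref{lm:balance} the cylinders $C$ form the rising class, and their heights are proportional to $s^+(C)-s^-(C)$.
Hence so are the heights $h_C$, and the numbers $|\delta(C)|$.
\end{proof}

\begin{Lemma}\label{lm:cycle}
Let $C_1,\dots,C_k$ be falling cylinders, indexed modulo $k$.
Suppose that in some transverse direction, the flow through the rising class identifies the top of $C_{i-1}$ with the bottom of $C_i$, for all $i$.
Let $m_i\leq M_i$ be the speeds of these two boundary components. Then $m_i+M_i$ does not depend on $i$.
\end{Lemma}
\begin{proof}
Tilt the direction slightly. Every separatrix then stays in a strip of the original direction.
Hence $s^-(C_i)=m_i$ and $s^+(C_i)=M_{i+1}$.
Lemma~\ref{lm:over} gives $M_{i+1}-m_i=\mu(M_i-m_{i+1})$ for some $\mu$, and summing over $i$ gives $\mu=1$.
\end{proof}

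\begin{Lemma}\label{lm:cluster}
Let $\A$ be a class of a decomposition, and let $W$ be the union of the saddle connections of $\ol\A$ in an admissible direction.
Then $\sum e_ps_p=0$ on each connected component of $W\cup P$.
\end{Lemma}
\begin{proof}
The holonomies of the edges of $W$ are proportional to the differences of the speeds of their endpoints.
So a rel deformation collapses $\A$ and shrinks $W$ to points. Call the limit $(Z,\omega_Z)$.
Letting first $\eps$ and then $W$ shrink, we reach a point in the closure of $\M$ with top level $Z$ and no horizontal nodes.
By (D3), $T$ contains $\rho'=\sum\xi(\partial_i)\partial_i^*/e_i$, where the $\partial_i$ bound a neighborhood of $W\cup P$.
The elements of $T$ that vanish on $G$ and $W$ are spanned by $\re\omega_Z$ and $\im\omega_Z$.
The class $\rho'$ is one of them and has no absolute periods on $Z$, so $\rho'=0$.
Pairing with $\xi$ gives $\sum\xi(\partial_i)^2/e_i=0$.
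Thus every $\xi(\partial_i)$ vanishes, and we conclude by summing over the curves around one component.
\end{proof}

\section{Degenerations in genus four}\label{sec:class}

From now on the surfaces of $\M$ have genus four.
We call a decomposition \emph{tame} if, on each component of $X'$, the following two conditions hold:
every run joins the least speed to the greatest speed, and every marked point has one of these two speeds or their mean.

A point of $P$ is \emph{active} if its speed is nonzero, and \emph{idle} if it is a regular point of speed zero.
We say that $\M'$, or a surface in it, is \emph{exceptional} if, up to idle points, $\M'$ contains the following surface.
Take two copies $E_1,E_2$ of a flat torus and a small $u\in\C$.
Slit both from $z'=-u$ to $z=u$, and glue them crosswise.
Mark the points $q=2u\in E_1$ and $q'=-2u\in E_2$.
The speeds of $q',z',z,q$ are proportional to $-2,-1,1,2$.

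\begin{Proposition}\label{prop:degen}
Let $X'$ be a degeneration that is not exceptional.
Then each component of $X'$ has exactly one positive speed and one negative speed, and these are opposite if the component has a point of speed zero.

If $X'$ has a decomposition that is not tame, then $X'$ is connected, its speeds are $-s,0,s$, and the only point of speed $s$ is a simple zero $p$. Moreover,
\begin{itemize}
\item[(a)] the core curves of one of the two classes span a subspace of dimension three of $H_1(X';\R)$;
\item[(b)] each class has two runs ending on the spine of $p$ whose lengths are in the ratio $1:2$.
\end{itemize}
\end{Proposition}

\subsection{First restrictions}
Let the $j$th component of $X'$ have genus $g_j$ and $n_j$ active points. Then $g_j\geq1$ and $n_j\geq2$.
The surface $X\setminus G$ is homeomorphic to $X'$ minus one point for each face of $G$.
A component of $G$ that is a tree has a single face, which is not active. Therefore
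\begin{equation}\label{eq:budget}
\sum_j(2g_j-2+n_j)=6+\chi(G)-\#\{\text{inactive faces of }G\}\leq 6 .
\end{equation}

A spine that contains no zero of $\omega'$ is a closed geodesic. We call it \emph{regular}.
By \eqref{eq:balance}, a regular spine of speed zero separates two cylinders of the same class.
Hence Lemmas~\ref{lm:balance}--\ref{lm:cluster} remain true if idle points are deleted from $P$.
We delete them in the rest of this section, except in Lemma~\ref{lm:three}.

\begin{Lemma}\label{lm:regular}
Consider a regular spine of speed $s\neq0$ that carries $k$ marked points.
The two adjacent cylinders have weight $k|s|$ and lie in different classes, and the lower one is rising if and only if $s>0$.
Two regular spines that bound a common cylinder have opposite speeds.
\end{Lemma}
\begin{proof}
The first assertion is \eqref{eq:balance}.
For the second, take a saddle connection crossing the cylinder.
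Each of its endpoints has only one separatrix in this direction inside the class of the cylinder.
So the saddle connection is a component of the graph $W$ of Lemma~\ref{lm:cluster}.
\end{proof}

In particular, a component of genus one has exactly two nonzero speeds, and they are opposite.

We call a horizontal saddle connection a \emph{peak} if it has a rising cylinder below it and a falling one above it, and a \emph{valley} in the opposite case.

\begin{Lemma}\label{lm:three}
Suppose that a component of $X'$ has exactly one positive speed $a$ and one negative speed $-b$.
\begin{enumerate}
\item If it has a point of speed zero, then $a=b$.
\item If a decomposition is not tame on this component, then some spine of speed zero contains a peak and a valley.
The zeros on this spine have total order at least two.
If the total order is two, then exactly one rising and one falling cylinder lie on each side of the spine.
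\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Assume that $a\neq b$. Call a cylinder \emph{low}, \emph{high} or \emph{long} according as its speeds are $\{-b,0\}$, $\{0,a\}$ or $\{-b,a\}$.
By \eqref{eq:balance}, a class contains a low cylinder if and only if it contains a high one.
We may assume that the falling class contains both.
In Lemma~\ref{lm:over}, the numbers $s^+-s^-$ of a low and a high cylinder belong to $\{a,b,a+b\}$, and their ratio is $b/a$.
Since the golden ratio is irrational, they equal $b$ and $a$.
Hence, in every non-admissible direction, the speed $a$ does not reach the top of a low falling cylinder.

It follows that only low cylinders are adjacent to such a top.
So the rising class also contains low cylinders, and the symmetric conclusions hold for it.
Suppose that a low cylinder shares a saddle connection with a high one. They are then in the same class.
A segment from a point of speed $a$ through this saddle connection crosses both cylinders and reaches a low cylinder of the other class, which is impossible.
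Thus low cylinders are adjacent only to low cylinders. This contradicts the connectedness of the component.

(2) By (1), a spine of speed zero contains a peak or a valley.
By \eqref{eq:balance}, its peaks and its valleys have the same total length.
So both classes occur on both sides of the spine.
A spine whose zeros have total order $m$ has Euler characteristic $-m$, so its neighborhood has at most $m+2$ boundary components.
\end{proof}

\subsection{Components whose zeros have the same speed}
Consider a component of genus at least two whose zeros all have speed $s_0$, and let $S$ be the underlying unmarked surface.
The rel deformation fixes $S$.
It moves a regular point $p$ on $S$ if $s_p\neq s_0$, and it can bring any given moving point into any given cylinder of $S$.
We give $p$ the \emph{mass} $s_p(s_p-s_0)$, and we scale the area of $S$ so that it equals the total mass.

A cylinder $C$ of $S$ is divided by regular spines into pieces of a common weight $w$.
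The sum of $|\delta|$ over the rising pieces equals the sum over the falling pieces.
By Lemma~\ref{lm:regular}, $w$ times this sum is the mass in $C$.
Thus, for a generic position of the marked points:
\begin{equation}\label{eq:mass}
\text{the area of any cylinder of $S$ equals the mass that it contains.}
\end{equation}
By the same lemma, all the points in one cylinder of $S$ have the same value of $|s_p|$.

\begin{Lemma}\label{lm:two:points}
If the only active points of the component are two regular points, then every decomposition is tame on it.
\end{Lemma}
\begin{proof}
The speeds can be taken to be $\pm1$, and $s_0=0$, so all cylinders of $S$ have integer area.
Suppose that there is a valley of speed zero.
The cylinder of $S$ above it has the positive point on its lowest regular spine, and the cylinder below it has this point on its highest one.
So they are the same cylinder, and its area is $1$.
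As the valley lies on both of its boundary components, this cylinder contains a transverse simple cylinder of smaller area.
This is a contradiction.
\end{proof}

\begin{Lemma}\label{lm:same}
If $S$ has genus two, then it has one positive and one negative speed, and every decomposition is tame on it.
\end{Lemma}
\begin{proof}
By \eqref{eq:budget} there are at most four active points.
Take a periodic direction of $S$ with a single spine.
It has at most two cylinders, so some Weierstrass point is the midpoint of a saddle connection.
This saddle connection lies on both boundary components of a cylinder, which therefore contains a smaller simple cylinder.
Hence $S$ has two cylinders of different areas. In the direction of the smaller one, some cylinder has at most half of the total area.

If a moving point were the only one with its value of $|s_p|$, all cylinders would have the same area, by \eqref{eq:mass}.
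So if two values $v\neq v'$ occur, each occurs twice and $s_0=0$.
The area of a cylinder then lies in $\{v^2,2v^2\}\cap\{v'^2,2v'^2\}$, which is empty because $v/v'$ is rational.
We may therefore assume that the moving points have speeds $\pm1$, and that $s_0\geq 0$.

\smallskip
\noindent{\bf Case $s_0>0$.}
If no moving point has speed $1$, we conclude by Lemma~\ref{lm:three}.
Otherwise the relation $\sum e_ps_p=0$ forces a double zero with $s_0=1/3$, and three points of speeds $1,-1,-1$.
Their masses are $2/3,4/3,4/3$.
Every cylinder can contain the first point, and every cylinder can contain the second, so every cylinder has area $2$ or $10/3$.
This is more than half of the total, a contradiction.

\smallskip
\noindent{\bf Case $s_0=0$.}
By Lemma~\ref{lm:two:points}, we may assume that the speeds are $1,1,-1,-1$.
Suppose that a decomposition is not tame.
By Lemma~\ref{lm:three}(2), $S$ has two horizontal cylinders $C_1,C_2$.
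We may take the lowest piece of $C_1$ to be rising, and that of $C_2$ to be falling.

Assume first that the highest piece of $C_1$ is rising.
Then the highest piece of $C_2$ is falling, and a valley joins the top of $C_2$ to the bottom of $C_1$.
Move by rel just past the collapse of the rising class, in such a way that a point of the lowest regular spine of $C_1$ crosses this valley.
The cylinder $C_2$ gains a point and loses none, contradicting \eqref{eq:mass}.

So the highest piece of $C_1$ is falling.
Then a valley lies on both boundary components of $C_1$, and a peak lies on both boundary components of $C_2$.
Each $C_i$ contains a smaller simple cylinder, so each has area $2$.
The cylinder $C_1$ contains the two positive points, on one spine.
It also contains a transverse simple cylinder $C'$ of area $1$.
Move the points horizontally until one positive point lies just outside $C'$, in an adjacent cylinder $C''$ parallel to $C'$.
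By \eqref{eq:mass} the other positive point lies in $C'$.
By Lemma~\ref{lm:regular}, both $C'$ and $C''$ have weight $1$.
But a cylinder of $S$ adjacent to a simple cylinder has a larger circumference.
\end{proof}

\subsection{Components with two zeros of different speeds}

\begin{Lemma}\label{lm:different}
Consider a component of genus two with zeros $z,z'$ of speeds $s>s'$.
Either it has one positive and one negative speed and every decomposition is tame on it, or $X'$ is exceptional.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lm:three}(2), in the first alternative it is enough to determine the speeds.
There are at most three active regular points.

In a decomposition, the unmarked surface has three cylinders.
The widest is crossed by a saddle connection from $z'$ to $z$ that is not invariant under the hyperelliptic involution.
It presents the surface as two tori $E_1,E_2$ glued along a slit.
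Move by rel until the slit has holonomy $(s-s')u$, where $u$ is small and its direction is not rational.
The marked points that have a common limit as $u\to0$ lie on a segment parallel to $u$, in the order of their speeds.
Let $[m_j,M_j]\supset[s',s]$ be the range of speeds on the segment of $E_j$ that contains the slit.
By Lemma~\ref{lm:cluster}, the speeds on any other segment sum to zero. So there is at most one other segment.

Fix a rational direction, and take $u$ small enough.
The closed leaves through the segments form thin bands. These make up one class, which we take to be rising.
Let $w_j$ be the weight of a closed leaf of $E_j$.
If the segments lie in different bands, then Lemma~\ref{lm:regular} shows that the regular marked points are endpoints of segments, and \eqref{eq:balance} gives
\begin{equation}\label{eq:tori}
M_j=w_j\ \text{ if } M_j>s,\quad 2s=\sum_{M_j=s}w_j,\qquad
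-m_j=w_j\ \text{ if } m_j<s',\quad -2s'=\sum_{m_j=s'}w_j .
\end{equation}

\smallskip
\noindent{\bf First case: there is another segment,} say on $E_1$, with speeds $\pm M$.
If $s=0$ or $s'=0$, then \eqref{eq:tori} requires two more regular points, which is too many.
So both zeros are active, there are no further points, and $[m_j,M_j]=[s',s]$.
Lemma~\ref{lm:cycle}, applied to the two falling cylinders of $E_1$, gives $s'=-s$.
By \eqref{eq:tori} we have $w_2=2s-w_1<2s$.

There is also a rational direction in which the two segments of $E_1$ lie in one band.
In this direction Lemma~\ref{lm:regular} excludes $M<s$, and if $M>s$ then \eqref{eq:balance} gives $w_2=2s$.
But by \eqref{eq:energy}, $2sw_2/\sum e_ps_p^2$ is the proportion of the area occupied by $E_2$, so $w_2$ does not depend on the direction.
Hence $M=s$, and we are in the first alternative.

\smallskip
\noindent{\bf Second case: there is no other segment.}
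Each $E_j$ contains one falling cylinder, and its height is proportional to $M_j-m_j$ in every rational direction.
Letting $u\to0$, we see that the lengths of the closed leaves of $E_1$ and $E_2$ have the same ratio in all rational directions.
So the tori are homothetic, and $(w_1,w_2)$ is proportional to the rational vector $(M_1-m_1,M_2-m_2)$.
By \eqref{eq:tori}, each of $(M_1,M_2)$ and $(-m_1,-m_2)$ is the image of $(w_1,w_2)$ under one of the matrices
\[
I=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
D=\begin{pmatrix}1&0\\0&\frac12\end{pmatrix},\quad
D'=\begin{pmatrix}\frac12&0\\0&1\end{pmatrix},\quad
J=\begin{pmatrix}\frac12&\frac12\\[1pt] \frac12&\frac12\end{pmatrix}.
\]
The sum of the two matrices has a positive rational eigenvector.
This excludes $I+D$, $I+D'$, $2D$ and $2D'$.
It also excludes $J+D$ and $J+D'$, whose eigenvalues are irrational.
The sum $2I$ would give $s=s'=0$.
The sums $2J$ and $I+J$ give $w_1=w_2$ and $M_j=-m_j=w_1$, which is the first alternative.

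Up to exchanging the tori, it remains to consider
$[m_1,M_1]=[-w_1/2,w_1]$ and $[m_2,M_2]=[-w_2,w_2/2]$.
There are then three rising cylinders, with speeds $[m_2,s']$, $[s',s]$ and $[s,M_1]$.
Apply Lemma~\ref{lm:over}, collapsing the falling class.
For both the first and the third rising cylinder, the greatest speed reaching the bottom is $s$, and the least speed reaching the top is $s'$.
Hence $s'-m_2=M_1-s$, that is, $w_1=w_2$.
The tori are thus isometric, and the component is the exceptional surface.
By \eqref{eq:budget}, $X'$ has no other component.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:degen}}
\begin{proof}
Components of genus one and two are covered by Lemmas~\ref{lm:regular}, \ref{lm:three}, \ref{lm:same} and~\ref{lm:different}.
By \eqref{eq:budget}, the only other possibility is that $X'$ is connected of genus three, with two active points.
The first assertion then follows from Lemma~\ref{lm:three}(1).

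Suppose that a decomposition is not tame.
By Lemma~\ref{lm:three} the speeds are $-s,0,s$, so the two active points have the same cone angle $2\pi e$.
The zeros of speed zero have total order $6-2e\geq2$.
Lemma~\ref{lm:two:points} excludes $e=1$, so $e=2$.
Each active spine borders three cylinders, and there is a single spine of speed zero, which borders four.
Thus there are five cylinders.
Each class has one cylinder with speeds $\{-s,0\}$ and one with speeds $\{0,s\}$.
One class, say $\A$, also has a cylinder with speeds $\{-s,s\}$.

The two cylinders of the other class $\B$ connect the three spines.
So the three core curves of $\A$ do not separate $X'$, which proves (a).
A valley of speed zero gives each class a run between the speeds $0$ and $s$.
The class $\A$ also has a run between $-s$ and $s$.
By \eqref{eq:balance}, the two cylinders of $\B$ are wider than the cylinders of $\A$.
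So they share a saddle connection, and $\B$ has such a run too. This proves (b).
\end{proof}

\section{Orbit closures with an exceptional degeneration}\label{sec:exc}

\begin{Proposition}\label{prop:exc}
At most two orbit closures $\M$ have an exceptional degeneration, one in $\Hc(3,3)$ and one in $\Hc(2,2,2)$.
\end{Proposition}

\begin{proof}
Equality holds in \eqref{eq:budget}.
No component of $G$ is a tree, since its face would be a zero of $\omega'$ of speed zero.
Hence there are no idle points, and $G$ has two components, each with one cycle and two faces.
The numbers $e_ps_p$ are $2,2,-2,-2$ for $p=q,z,z',q'$, and they sum to zero over the faces of a component.
So the faces are paired either as $\{q,z'\},\{z,q'\}$ or as $\{q,q'\},\{z,z'\}$.

Take the surface $X'$ of the definition, with the horizontal direction rational and $\im u>0$. Its cylinders are the following.
\[
\begin{array}{l|ccc|cc}
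 &A_1&A_2&A_3&B_1&B_2\\ \hline
\text{top}&q&z&z'&z'&q'\\
\text{bottom}&z&z'&q'&q&z\\
\delta&1&2&1&-3&-3\\
\text{circumference}&1&2&1&1&1
\end{array}
\]
All of them are simple, except $A_2$.
Let $\eps$ be real.
Where the boundary of a cylinder of $X'$ passes through a marked point, its boundary on $X(\eps)$ follows a path in $G$.
This path may be trivial. We orient it from left to right and call it a \emph{passage}.
The face of a point $p$ consists of $2e_p$ passages, lying alternately on bottoms and on tops of cylinders.
Rotating $\eps$ by $\pi$ reverses all orientations and moves each passage to the next position.
Let $a,a'$ be the passages on the bottom and the top of $B_1$, and let $b,b'$ be those of $B_2$.
Every passage is one of these four for a suitable argument of $\eps$.

\smallskip
\noindent\underline{Step 1: conditions on the passages.}
Choose $\xi_B\in T$ that vanishes on the core curves of $B_1,B_2$ and is positive on the edges of $G$.
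Deform $X(\eps)$ by $i\eta\xi_B$, with $\eta$ small.
For $\eta>0$, the cylinder $B_1$ becomes simple, with the terminal point of $a$ on its bottom and the initial point of $a'$ on its top.
For $\eta<0$ the other two endpoints appear instead. The same holds for $B_2$.
The two heights remain equal. Comparing their one-sided derivatives at $\eta=0$, we get
\begin{equation}\label{eq:passages}
|a|+|a'|=|b|+|b'| .
\end{equation}

For $\eta\neq0$ the class $\{B_1,B_2\}$ is generic, so it defines a degeneration, with a graph $G^*$ and a class $\rho^*$.
By Lemma~\ref{lm:speeds}, $\rho^*$ is nonzero on both core curves.
So $G^*$ has exactly one edge in each cylinder, and the faces on the two sides of this edge have different speeds.
Each edge therefore lies on a cycle of $G^*$: either both are loops, or they have the same two endpoints.
We apply this with both signs of $\eta$.
For the pairing $\{q,z'\},\{z,q'\}$, it shows that $aa'$ and $bb'$ are closed paths.
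For the pairing $\{q,q'\},\{z,z'\}$, it shows that $ab'$ and $ba'$ are closed paths.

In both cases every edge of $G$ lies on a closed oriented path. So $G$ is a union of two oriented circles.
They have the same length, because $|e_ps_p|$ is constant.
The nontrivial passages of a face partition the corresponding circle.
Every vertex of $G$ is a zero of $\omega$, so it is an endpoint of a passage.

\smallskip
\noindent\underline{Step 2: the pairing $\{q,z'\},\{z,q'\}$.}
The passages of $q$ are a trivial path and a full circle, based at the same vertex.
By Step 1, all the passages of $z'$ begin and end at this vertex, so the circle has no other vertex.
The same is true of the second circle, and $X(\eps)\in\Hc(3,3)$.
Choose the argument of $\eps$ so that $a$ and $a'$ are nontrivial.
By \eqref{eq:passages}, so are $b$ and $b'$.
The cylinder diagram of $X(\eps)$ is now determined.

\smallskip
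\noindent\underline{Step 3: the pairing $\{q,q'\},\{z,z'\}$.}
As before, the circle with faces $q,q'$ has a single vertex $v$.
Choose $\eps$ so that $a$ and $b'$ are nontrivial. Then $|b|=|a'|$ by \eqref{eq:passages}.
If $b$ is not closed, then $b$ and $a'$ are complementary halves of the second circle, which has exactly two vertices.
In this case $X(\eps)\in\Hc(2,2,2)$, and its cylinder diagram is determined.

Suppose that $b$ is closed. We will reach a contradiction.
The second circle then has a single vertex $v'$.
Rotating $\eps$ by $2\pi$ if necessary, we make $b$ and $a'$ trivial.
The nontrivial passages of $z$ and $z'$ then lie on $A_1$ and $A_3$.
Choose $\xi_A\in T\setminus T_0$ that vanishes on the core curves of the $A_i$.
It is nonzero on the four boundary saddle connections of $A_2$.
So a small deformation by $i\eta\xi_A$ makes all three $A_i$ simple.

The resulting degeneration has a graph with three edges: one from $v'$ up to $v$, one from $v$ up to $v'$, and a loop at $v'$.
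This graph is a figure eight.
The speeds on the two sides of an edge differ by $\pm\rho^*(\alpha_{A_i})$, which is proportional to the circumference of $A_i$.
So there are three faces, and the speeds of the two inner ones differ from that of the outer one by amounts in the ratio $1:2$.
The two inner faces have nonzero holonomy, so they are active.
This degeneration is connected and has exactly three marked points, with three different speeds.
By Proposition~\ref{prop:degen}, the outer face has speed zero and the inner faces have opposite speeds.
This contradicts the ratio $1:2$.

\smallskip
\noindent\underline{Step 4: the diagram determines $\M$.}
The space $T_0$ is determined by $X'$, and it contains the classes $\sigma_\A,\sigma_\B$ of $\A=\{A_1,A_2,A_3\}$ and $\B=\{B_1,B_2\}$.
Let $\xi_A\in T$ vanish on the core curves of $\A$ and take the value $1$ on each circle of $G$.
The lengths of the edges of $G$ are known up to scale, so these conditions determine $\xi_A$ on all horizontal saddle connections.

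The rate of change of the height of $A_i$ along $i\eta\xi_A$, $\eta>0$, is the value of $\xi_A$ on a cross curve of $A_i$ whose endpoints are determined by these data.
The three rates are proportional to $1,2,1$.
So $\xi_A$ is determined on the cross curves of $\A$, modulo $\sigma_\A$.
Subtracting a known multiple of $\re\omega'$ from $\xi_A$ gives a class that vanishes on the core curves of $\B$.
The same argument determines it on the cross curves of $\B$, modulo $\sigma_\B$.
Hence $T=T_0\oplus\R\xi_A$ is determined.
Two orbit closures with the same diagram thus contain a common surface with periods $\omega'+\eps\xi_A$, and have the same tangent space there. They are equal.
\end{proof}

\section{Prototypes}\label{sec:proto}

We call $X\in\M$ a \emph{prototype} if the following conditions hold:
\begin{itemize}
\item $X$ is filled by two horizontal classes $H_1,H_2$, and also by two vertical classes $V_1,V_2$;
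\item the cylinders of $H_1$ are disjoint from those of $V_1$;
\item the vertical direction is admissible for $H_1$, and the horizontal direction is admissible for $V_1$.
\end{itemize}
The saddle connections bounding the cylinders of $H_1$ are annihilated by the three independent classes $\sigma_{H_1},\sigma_{H_2},\sigma_{V_1}$.
So $H_1$ is generic, and likewise $V_1$.
Let $X_H$ and $X_V$ be the degenerations obtained by collapsing $H_1$ and $V_1$.
By Lemma~\ref{lm:classes}(2), the class $\rho$ of $X_H$ is a combination of $\sigma_{V_1}$ and $\sigma_{V_2}$.
Hence $V_1,V_2$ are the two classes of a vertical decomposition of $X_H$.
Similarly, $H_1,H_2$ are the classes of a horizontal decomposition of $X_V$.

\subsection{Existence of prototypes}

\begin{Lemma}\label{lm:proto}
\begin{enumerate}
\item Every generic class can be deformed in $\M$ to the class $H_1$ of a prototype.
\item If we shear $H_1$ so that another admissible direction becomes vertical, we get a prototype with the same $H_2$ and $V_1$. The same holds with the two directions exchanged.
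\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $\A$ be the class. We may assume that it is horizontal, that all horizontal saddle connections are $\M$-parallel to it, and that the vertical direction is admissible.
The image of $\ol\A$ in the degeneration $X'$ is a union of horizontal saddle connections.
By Lemma~\ref{lm:speeds}, a real rel deformation shrinks all the horizontal saddle connections of $X'$ at the same rate.
Reinserting $\ol\A$, scaled horizontally, lifts this deformation to $\M$.

Fix a rational direction of $X'$ that is not horizontal.
Once the horizontal saddle connections are short enough, the cylinders in this direction that cross them are thin.
By Lemma~\ref{lm:balance}, one class $V_1$ has no thin cylinder, so it avoids the image of $\ol\A$.
Shear the whole surface to make $V_1$ vertical, and undo this shear on $\A$.
Then shear $V_1$ until the horizontal direction is admissible for it.

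The class $\im\omega'$ now vanishes on two saddle connections, one crossing $V_1$ and one not.
They define independent linear forms on $T_0$, so $\im\omega'$ is proportional to a rational class.
Hence $X'$ is horizontally periodic, and so is $X$.
By Lemma~\ref{lm:classes}(2), $X$ is a prototype.

(2) The new degeneration $X_H$ still contains the vertical cylinders of $V_1$.
So it is vertically periodic, and so is the sheared surface.
The vertical cylinders disjoint from $H_1$ are unchanged, and the others form one class by Lemma~\ref{lm:classes}.
\end{proof}

We call the surfaces in Lemma~\ref{lm:proto}(2) the \emph{horizontal} and \emph{vertical shears} of $X$. They include $X$ itself.

\subsection{Tame prototypes}
A \emph{gate} is a saddle connection that separates $H_1$ from $H_2$.
A \emph{block} is a connected component of the interior of $\ol{H_1}$ minus $\Sigma$.
Given a point of $\ol{H_2}\cap\ol{V_2}$, let $d$ be the length of the horizontal run of $V_2$ in $H_2$ through it, and let $x\in[-d/2,d/2]$ be its signed distance from the middle of this run.
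The functions $d$ and $x$ extend by continuity to the gates.
They do not change under horizontal shears, since they depend only on $H_2$ and $V_1$.

\begin{Proposition}\label{prop:blocks}
Suppose that, for every horizontal shear of a prototype $X$, the vertical decomposition of $X_H$ is tame.
Then $d$ is constant, and there is $\tau>0$ with the following property.
For each block there is an interval
\[
I\in\{[-d/2,d/2],\ [-d/2,0],\ [0,d/2]\}
\]
such that $x$ maps every gate of the block isometrically onto $I$, and every run of the block has length $|I|/\tau$.
Moreover, the block is a translation cover of the cylinder obtained from $I\times[0,|I|/\tau]$ by identifying the vertical sides, by a map which is given by $x$ on the gates.
\end{Proposition}

\begin{proof}
The endpoints of a gate are marked points of $X_H$.
By tameness, $x$ maps the gate onto one of the three intervals above, where for the moment $d$ depends on the gate.
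We call the gate \emph{full} in the first case.

We denote by $t$ the direction of the vector $(t,1)$.
The runs of $H_1$ have bounded height, because $H_1$ is a class of a decomposition of $X_V$.
So the admissible directions form a discrete subset of $\R$, which is unbounded on both sides.
For an admissible $t$, tameness of the corresponding shear gives:
\begin{itemize}
\item[$(*)$] the two ends of a run of $H_1$ in direction $t$ have the same $d$ and the same $x$;
\item[$(**)$] if a segment of $\ol{H_1}$ in direction $t$ joins a zero to an interior point of a gate, then $x=0$ at this point.
\end{itemize}
Let $-\tau'<0<\tau$ be consecutive admissible directions.

\smallskip
\noindent\underline{Step 1: the rectangles.}
Cut $\ol{H_1}$ along the vertical separatrices.
We get rectangles, each of which corresponds to one of the three intervals.
Consider one of them, of width $\ell$ and height $h$.
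Let $l^-\leq l^+$ be the heights of the lowest and the highest zero on its left side, and define $r^-\leq r^+$ in the same way on its right side.

For small $t>0$, consider the runs in direction $t$ that pass between the zeros at heights $l^-$ and $r^+$.
They form a strip of width $\ell-t(r^+-l^-)$, and the values of $x$ at their two ends differ by $th$.
This strip persists as long as no saddle connection appears, that is, for $t<\tau$.
By $(*)$ its width is zero at $t=\tau$.
Arguing in the same way for $t<0$, we get
\begin{equation}\label{eq:strip}
r^+-l^-=\ell/\tau,\qquad l^+-r^-=\ell/\tau' .
\end{equation}
If the top and the bottom of the rectangle are whole gates, then its four corners are zeros. So $\tau=\tau'$ and $h=\ell/\tau$.

Otherwise $\ell=d/2$, and the top or the bottom is half of a full gate.
By symmetry, assume that the interval is $[-d/2,0]$ and that the top gate is full.
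Then $l^-=0$, $l^+=h$ and $r^+<h$.
For $-\tau'<t<\tau$, the separatrix in direction $t$ from the zero at height $r^+$ meets the top gate at $x=t(h-r^+)$.
By $(**)$ we must have $\tau(h-r^+)=\tau'(h-r^+)=d/2$.
With \eqref{eq:strip}, this gives $\tau=\tau'$, $h=d/\tau$ and $r^-=r^+=h/2$.
In particular the bottom gate is full too.

In all cases $\tau=\tau'$, so the admissible directions are the multiples of $\tau$.
Our argument applies to each of them.
We conclude that a run in an admissible direction joins two gates with the same $d$ and the same interval $I$, and that its height is $|I|/\tau$.

\smallskip
\noindent\underline{Step 2: the gluings.}
On each rectangle, extend $x$ so that it is constant on vertical segments, and let $y$ be the height above the bottom.
If a side of a rectangle has $x$ in the interior of the interval $I$ of its gates, then its only zero is its midpoint.
Each half of such a side is glued to a rectangle with a common gate, so $d$, $I$, $x$ and $y$ match.

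The other gluings join a side where $x$ is the right endpoint of $I$ to a side where $x$ is the left endpoint of an interval $I'$.
Take a generic point of such a gluing, at heights $y$ and $y'$ in the two rectangles, and follow the run in direction $\tau$ through it.
Going down, it reaches a gate with the data $d,I$ of the first rectangle after a height $y$.
Going up, it reaches a gate with the data $d',I'$ of the second after a height $|I'|/\tau-y'$.
By Step 1 we get $d=d'$, $I=I'$ and $y=y'$.

Thus $d$ and $I$ are constant on each block, and $(x,y)$ is the required covering map.
By tameness, $d$ is also constant on each cylinder of $H_2$, and takes the same value on adjacent ones.
Since $X\setminus\Sigma$ is connected, $d$ is constant.
\end{proof}

\subsection{Orbit closures with no exceptional degeneration}

\begin{Proposition}\label{prop:nonexc}
If $\M$ has no exceptional degeneration, then either $\M=\Prym(6)$, or $\M$ consists of branched covers of surfaces in $\Hc(2)$.
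\end{Proposition}

\begin{proof}
\noindent\underline{Step 1: some prototype satisfies the hypothesis of Proposition~\ref{prop:blocks}.}
If all decompositions of all degenerations are tame, any prototype will do.
Otherwise, Proposition~\ref{prop:degen}(a) gives a class on some $X(\eps)$ whose core curves span a subspace of dimension three in homology.
Make it generic, and use Lemma~\ref{lm:proto} to make it the class $H_1$ of a prototype.

Suppose that, for some horizontal shear $X$, the vertical decomposition of $X_H$ is not tame. Its speeds are then $-s,0,s$.
Glue the cylinders of $V_1$ to one another along the horizontal runs of $V_2$ in $X_H$. This gives a closed translation surface $Z$.
The complement of a finite set in $Z$ is homeomorphic to the complement in $X_H$ of $P$ and of the horizontal saddle connections in $\ol{V_2}$.
The latter complement embeds in $X\setminus\ol{H_1}$.
So the genera of the components of $Z$ sum to at most $4-3=1$, and $Z$ is a torus.

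Lemma~\ref{lm:cycle} therefore applies to the cylinders of $V_1$.
Some $M_i$ equals $s$ and some $m_i$ equals $-s$, so $m_i+M_i=0$ for all $i$.
Hence every run of $V_2$ joins $-s$ to $s$. This contradicts Proposition~\ref{prop:degen}(b).

\smallskip
\noindent\underline{Step 2: the same hypothesis holds with the two directions exchanged.}
Suppose that, for some vertical shear, the horizontal decomposition of $X_V$ is not tame.
The shear does not change $H_1$ or $V_2$, so the conclusions of Proposition~\ref{prop:blocks} still hold.
In particular, the circumference of every cylinder of $H_2$ on $X_V$ is a multiple of $d$.
The spine of the point $p$ of Proposition~\ref{prop:degen} consists of two gates.
By Proposition~\ref{prop:degen}(b) and Proposition~\ref{prop:blocks}, their lengths are $d$ and $d/2$.
So the cylinders of $H_2$ along this spine have total circumference $3d/2$, a contradiction.

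\smallskip
\noindent\underline{Step 3: the covering.}
Apply Proposition~\ref{prop:blocks} in both directions.
We get constants $d,d'$ and coordinates $(x,y)$ that map $\ol{H_2}\cap\ol{V_2}$ by local translations onto
\[
R=[-d/2,d/2]\times[-d'/2,d'/2].
\]
Here $d'$ is the common length of the runs of $H_2$.
The horizontal decomposition of $X_V$ is tame, so by Lemma~\ref{lm:balance} the runs of $H_1$ also have a common length.
Hence either all blocks of $H_1$ have $|I|=d$, or all have $|I|=d/2$. The same holds for $V_1$.

For each interval $I$ that occurs for $H_1$, attach the cylinder of Proposition~\ref{prop:blocks} to $R$ as a handle, joining $I\times\{d'/2\}$ to $I\times\{-d'/2\}$.
Do the same for $V_1$ on the vertical sides of $R$.
We obtain a translation surface $Y$ with a single zero, and its genus is the number of handles, which is two, three or four.
The maps defined on $\ol{H_2}\cap\ol{V_2}$ and on the blocks agree along the gates.
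They define a translation covering $\pi\colon X\to Y$.

The classes $\sigma_{H_1},\sigma_{H_2},\sigma_{V_1},\sigma_{V_2}$ have a nondegenerate intersection matrix, so they span $T$.
They are pulled back from $H^1(Y,\pi(\Sigma);\R)$.
Thus $\pi$ persists on an open subset of $\M$.

If $Y\in\Hc(2)$, then all of $\M$ consists of covers, because the locus of covers of surfaces in $\Hc(2)$ is closed and invariant, and our open set meets a dense orbit.
By the Riemann--Hurwitz formula, $Y$ cannot have genus three.
If $Y$ has genus four, then $\pi$ is an isomorphism.
The rotation of $R$ by $\pi$ extends to an involution of $Y$ that exchanges the handles in pairs.
It fixes only the center of $R$ and the zero, and it acts by $-1$ on $T$.
So $\M\subset\Prym(6)$.
The locus $\Prym(6)$ is isomorphic to the stratum $\mathcal Q(5,-1)$ of quadratic differentials, which has dimension four and is connected \cite{La}.
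Hence $\M=\Prym(6)$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{thm:loci} and Corollary~\ref{cor:loci}}
\begin{proof}
By Propositions~\ref{prop:exc} and~\ref{prop:nonexc}, apart from $\Prym(6)$ and loci of covers, there are at most two arithmetic orbit closures of rank two and rel zero in genus four.
One lies in $\Hc(2,2,2)$ and the other in $\Hc(3,3)$.
By \cite{MMW,EMMW}, $\Omega G$ and $\Omega A$ are such orbit closures.
They contain primitive Teichm\"uller curves, so they are not loci of covers. This proves the theorem.

By \cite[Theorem 1.5]{Wr14}, the product of the rank and the degree of the field of definition is at most the genus.
So a nonarithmetic orbit closure of rank two in genus four is algebraically primitive, with a quadratic field of definition.
By the main theorem of \cite{AA}, the only such orbit closure is the $(1,1,1,7)$ locus. This proves the corollary.
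\end{proof}

\subsection{Proof of Theorem~\ref{thm:curves}}
\begin{proof}
A primitive Teichm\"uller curve in genus four is not generated by a torus cover, so its field of definition has degree at least two \cite{GJ}.
By \cite[Theorem 1.5]{EFW}, in a given genus only finitely many Teichm\"uller curves have degree greater than two.
By the same theorem, all but finitely many closed orbits of degree two have codimension two in an arithmetic orbit closure $\M$ of rank two.
Such an $\M$ has dimension four, so its rel is zero.
As it contains a primitive surface, it is not a locus of covers.
By Theorem~\ref{thm:loci}, it is $\Prym(6)$, $\Omega G$ or $\Omega A$.
\end{proof}

\end{document}
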